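\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\pr}{pr}

\title{Classification and Renormalization of\\ Stabilizer States in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify translation-invariant topological Pauli stabilizer codes on three-dimensional lattices of qudits of prime dimension, including qubits. We assume nothing about the mobility of excitations, and the codes need not be CSS. The point charges of a code carry a quadratic form, their topological spin. We prove that the module of charges with this form is a complete invariant up to Clifford quantum cellular automata, ancillas and coarse-graining, and we determine which invariants occur. Every code reduces to three-dimensional toric codes together with an explicit code built from two commuting isometries of a quadratic form over $\mathbb F_p[z^{\pm1}]$. Using the arithmetic of function fields, we deduce that every code reaches a bifurcating fixed point of entanglement renormalization after finitely many steps, and we characterize the foliated codes.
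\end{abstract}

\tableofcontents

\section{Introduction}

Many of the known exactly solvable models of topological order are translation-invariant stabilizer codes. In two dimensions, for qudits of prime dimension, every topological code of this kind is a sum of toric codes \cite{Bombin,Haah2D}. In three dimensions one finds the toric code and its fermionic version \cite{LW}, but also Chamon's model, Haah's cubic code, fractal spin liquids and the X-cube model \cite{Chamon,HaahCubic,Yoshida,VHF}. These fracton models have infinitely many superselection sectors, and their excitations cannot move freely. They have been sorted into broad types \cite{DKCW}, but not classified.

The problem has an algebraic formulation due to Haah \cite{HaahModules}. Let $R=\mathbb F_p[x^{\pm1},y^{\pm1},z^{\pm1}]$. Pauli operators modulo phases form a free $R$-module $P$ with an anti-hermitian form, and a topological code is a submodule $L$ with $L=L^\perp$. Localized excitations, modulo those created by local operators, form the charge module $Q$. Ruba and Yang \cite{RYWitt} take the classification of such $L$ as their central question. In two dimensions they prove that $Q$ is a finite group on which the topological spin is a nondegenerate quadratic form.

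We solve the classification problem in three dimensions for every prime $p$. The starting point is that, in a suitable basis of the lattice, $Q$ is finitely generated over $S=\mathbb F_p[z^{\pm1}]$. Seen along the $z$ axis, every charge can then be moved in the $xy$ plane, at the price of spreading in the $z$ direction. The T-junction process of \cite{LW} therefore defines a quadratic form $\theta:Q\to\mathbb F_p$, even for fractons. Our results are the following.
\begin{enumerate}
\item Two codes are related by a Clifford quantum cellular automaton (QCA), after coarse-graining and adding ancillas, if and only if their pairs $(Q,\theta)$ become isomorphic after coarse-graining (Theorem~\ref{thm:main}). If there are no fully mobile charges, no coarse-graining is needed (Theorem~\ref{thm:pure}). Each equivalence class contains at most four classes under finite-depth Clifford circuits, and at most two for qubits.
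\item After coarse-graining, every code is equivalent to a sum of three-dimensional toric codes, at most one of them fermionic, and an explicit code built from a unimodular quadratic form over $S$ with two commuting isometries. All such data occur (Theorem~\ref{thm:structure}). In particular, each independent fully mobile charge splits off a toric code, also in the presence of fractons. This was conjectured by Dua, Kim, Cheng and Williamson \cite{DKCW}.
\item Every code has a coarse-graining $\mathcal D$ whose entanglement renormalization by finite-depth circuits takes the form $\mathcal D\to\mathcal D\oplus\cB$, $\cB\to\cB^{\oplus p}$, where $\cB$ is a CSS code attached to smooth curves (Theorem~\ref{thm:RG}). Haah discovered this behavior in the cubic code \cite{HaahBif}, and it was found in many further examples in \cite{DSWC}.
\item A code is foliated, meaning that renormalization produces only layers of two-dimensional toric codes \cite{SSWC}, if and only if the charges that can move in a plane span a subspace of finite codimension in $Q$ (Corollary~\ref{cor:foliated}).
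\end{enumerate}
We do not treat qudits of composite dimension.

The closest earlier results are these. Song \cite{Song} proves that a CSS code whose excitations lie in a single homological degree is determined by its charge module. This contains the CSS case of Theorem~\ref{thm:pure} for isomorphisms that respect the $X$ and $Z$ sectors. Classes of codes that decouple into toric codes are treated in \cite{Song,LiW,HWSG}, and fully mobile codes are studied through duality and $L$-theory in \cite{RYPoincare,YY}. Shirley, Wickenden, Yang, Beaudry and Hermele \cite{SWYBH} attach a braided fusion complex to every code. For pointlike theories of odd fusion order they show that this complex is determined by the charge module and a braiding isomorphism, and they leave the corresponding description at even order open. That theorem classifies excitation theories. Ours produces equivalences between the codes themselves, and it covers qubits and codes with loop excitations. Finally, \cite{WQDH,WSBH} show that a planon-modular order of prime fusion order is foliated provided that it has a renormalization fixed point. Theorem~\ref{thm:RG} supplies fixed points for stabilizer codes.

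Several of our tools have precedents. The form $\theta$ is a version of the windmill self-statistics of \cite{STSH}, and our use of one-sided power series follows \cite{RYWitt}. Unimodular quadratic forms over $S$ appear in \cite{WSBH} for systems with only planons, and Proposition~\ref{prop:perfect} is an instance of the excitation--detector principle of \cite{WSBH,SWYBH}. Lemma~\ref{lem:split} is a stabilization device of the kind used in algebraic surgery. Proposition~\ref{prop:frobenius} is a quadratic analogue of finite Frobenius representation type for curves \cite{SVdB,Shibuta}.

Section~\ref{sec:codes} fixes conventions and gives a criterion for one code to be a summand of another. Section~\ref{sec:spin} constructs $\theta$. Section~\ref{sec:class} contains the classification, and Section~\ref{sec:RG} treats renormalization. Appendix~\ref{app} proves a finiteness statement for hermitian lattices.

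\section{Stabilizer codes and their charges}\label{sec:codes}

\subsection{Codes and equivalences}

Let $k=\mathbb F_p$, $\Lambda=\ZZ^3$ and $R=k[\Lambda]$, with monomials $x^\lambda$ and involution $\ol{x^\lambda}=x^{-\lambda}$. The augmentation ideal is $\m$, and a subscript $0$ on a polynomial or series denotes its constant term. Finitely generated projective modules over Laurent polynomial rings over $k$ are free \cite{Swan}.

We write $M^*=\Hom_R(\ol M,R)$ for the module of antilinear functionals. Forms are sesquilinear, antilinear in the first variable, and $\mu^\dagger(u,v)=\ol{\mu(v,u)}$. A form $\Delta$ is \textbf{even} if $\Delta^\dagger=-\Delta$ and $\Delta(u,u)_0=0$ for all $u$. On a free module every even form is $\mu-\mu^\dagger$ for some $\mu$: keep the matrix entries above the diagonal, and the terms with lexicographically positive exponents on the diagonal.

A \textbf{symplectic module} is a finitely generated free module $P$ with an even form $\Omega$ that induces an isomorphism $P\cong P^*$. We put $\omega=\Omega_0$. The \textbf{standard} symplectic modules are $F\oplus F^*$, with $F$ free and
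\[
\Omega\big((u,\phi),(v,\phi')\big)=\phi'(u)-\ol{\phi(v)}.
\]
They describe Pauli operators modulo phases. As in \cite{HaahModules,RYWitt}, we ignore the phases of stabilizers.

\begin{defn}
A \textbf{code} is a pair $\cC=(P,L)$, where $P$ is a symplectic module that becomes standard after adding a standard module, and $L=L^\perp$ is a submodule. The codes $(F\oplus F^*,F)$ are \textbf{trivial}. Adding a trivial code is called adding ancillas.
\end{defn}

If a Lagrangian $L$ is a direct summand of a symplectic module $P$, then it has a Lagrangian complement, and $(P,L)$ is isomorphic to a trivial code \cite[Section 4.3]{RYWitt}.

The \textbf{coarse-graining} $M^{(m)}$ of a module $M$ is the same vector space, with $x^\lambda$ acting as $x^{m\lambda}$. Forms and functionals keep their constant terms. Equivalently, one restricts scalars to $k[m\Lambda]$, composes forms and functionals with the projection $\pr:R\to k[m\Lambda]$ that discards the other monomials, and identifies $m\Lambda$ with $\Lambda$. This operation commutes with $M\mapsto M^*$ and takes a code $\cC$ to a code $\cC^{(m)}$.

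\begin{defn}
We write $\cC\simeq\cC'$ if the codes become isomorphic after adding ancillas. They are \textbf{equivalent}, $\cC\sim\cC'$, if $\cC^{(m)}\simeq\cC'^{(m)}$ for some $m$. For codes in standard modules with fixed bases, we write $\cC\approx\cC'$ if an equivalence can be implemented by a periodic Clifford circuit of finite depth and range.
\end{defn}

An isomorphism of standard modules is a Clifford QCA. Let $\mathfrak C$ be the abelian group of periodic Clifford QCAs modulo periodic circuits and shifts, with ancillas allowed. Haah \cite{HaahQCA} proves that the subgroup represented by $\Lambda$-invariant QCAs is the Witt group of quadratic forms over $\mathbb F_p$. It has order $2$ for $p=2$ and order $4$ otherwise. The same holds for each $m\Lambda$, so this subgroup is all of $\mathfrak C$.

For every QCA $\alpha$, the sum $\alpha\oplus\alpha^{-1}$ is a circuit \cite{ANW}, and it is Clifford if $\alpha$ is. If $\alpha$ preserves the trivial code, we may let $\alpha^{-1}$ act on ancillas. This applies in particular to shifts. Hence:
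\begin{equation}\label{eq:circuit}
\text{if a QCA giving $\cC\sim\cC'$ preserves the trivial code or is zero in $\mathfrak C$, then $\cC\approx\cC'$.}
\end{equation}
An equivalence class therefore contains at most $|\mathfrak C|$ circuit classes.

\subsection{Charge modules}

The syndrome map $\partial:P\to L^*$ is $\partial u=\Omega(\cdot,u)|_L$. Its kernel is $L$. Its cokernel is the \textbf{charge module} $Q\cong\Ext^1_R(\ol{P/L},R)$ of \cite{RYHom}. The largest finite submodule $A\subset Q$ consists of the \textbf{fully mobile} charges, those fixed by a subgroup of finite index in $\Lambda$. We call a code \textbf{pure} if $A=0$. The next lemma collects standard facts.

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item $Q$ has Krull dimension at most one. Hence $\Hom_R(Q,R)=\Ext^1_R(Q,R)=0$.
\item If the code is pure, then $L$ is free.
\item If $Q=0$, then the code is isomorphic to a trivial code.
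\end{enumerate}
\end{lem}
\begin{proof}
1. The module $P/L\cong\partial P$ is torsion-free, so it is free at primes of height at most one. Thus $Q$ is supported in codimension at least two, and $R$ is regular.

2. At each maximal ideal, $Q$ has depth at least $1$ and the dual module $L^*$ has depth at least $2$. By the depth lemma, $\partial P$ has depth at least $2$, and then $L$ has depth $3$. So $L$ is projective.

3. Here $P/L\cong L^*$ is free, so $L$ is a direct summand.
\end{proof}

A \textbf{frame} is a basis $x,y,z$ of the group of monomials. Given a frame, we put $S=k[z^{\pm1}]$. The frame is \textbf{admissible} for a code if $Q$ is finitely generated over $S$.

\begin{lem}
Any finite set of codes has a common admissible frame. It remains admissible after coarse-graining.
\end{lem}
\begin{proof}
Let $Q$ be the sum of the charge modules, and let $f\neq0$ annihilate it. Choose a surjection $v:\Lambda\to\ZZ$ that is injective on the exponents of $f$. As a Laurent polynomial in one variable over $k[\ker v]$, $f$ has invertible extreme coefficients. Hence $Q$ is finitely generated over $k[\ker v]$. It still has dimension at most one, so the argument can be repeated once. The last claim holds because $S$ is finite over $k[z^{\pm m}]$.
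\end{proof}

From now on we fix a frame that is admissible for the codes under discussion. Then $A$ is the $S$-torsion submodule of $Q$, and a code is pure exactly when $Q$ is free over $S$.

\subsection{A splitting criterion}

For a code $(P,L)$, we call a form on $P$ \textbf{negligible} if it equals $\mu-\mu^\dagger$ for a form $\mu$ with $\mu(P,L)=0$. Negligible forms make up a group.

\begin{lem}\label{lem:split}
Let $\cC,\cC'$ be codes and let $f:P\to P'$ be a linear map with $f(L)\subset L'$. Suppose that $\Omega-f^*\Omega'$ is negligible. Then $\cC'\simeq\cC\oplus\cC''$ for some code $\cC''$, and the resulting projection $Q'\to Q$ is induced by $\alpha\mapsto\alpha\circ f$.
\end{lem}
\begin{proof}
Write $\Omega-f^*\Omega'=\mu-\mu^\dagger$ with $\mu(P,L)=0$, and add the trivial code $(P\oplus P^*,P)$ to $\cC'$. The map
\[
P\to P'\oplus P\oplus P^*,\qquad u\mapsto\big(fu,\,u,\,\mu(\cdot,u)\big)
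\]
preserves the forms and sends $L$ into $\widetilde L'=L'\oplus P\oplus0$. Since $P$ is symplectic, the target is an orthogonal sum $P\oplus P''$. The module $P''$ is symplectic, and it is stably standard because $P$ and $P'$ are.

If $(u,u'')\in\widetilde L'$, then $u$ is orthogonal to $L$, so $u\in L$. Thus $\widetilde L'=L\oplus L''$, with $L''$ Lagrangian in $P''$. The projection of charges is restriction of functionals to $L$. For a functional that vanishes on the ancillas, this is composition with $f$.
\end{proof}

\section{Topological spin}\label{sec:spin}

We create each charge by semi-infinite operators whose projections to the $xy$ plane are strings. The commutators of three such operators define the spin. A fourth direction is used to prove nondegeneracy.

\subsection{Construction of the quadratic form}

Let $\widetilde R$ be the $R$-module of all series $\sum_{m,n\in\ZZ}s_{mn}x^my^n$ with $s_{mn}\in S$. It contains the rings
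\[
R_1=S((x))[y^{\pm1}],\quad R_2=S((y))[x^{\pm1}],\quad R_3=S((x^{-1}))[y^{\pm1}],\quad R_4=S((y^{-1}))[x^{\pm1}],
\]
attached to the four coordinate rays of the plane. It also contains $R_{12}=S[[x,y]][x^{-1},y^{-1}]$ and its analogues $R_{23},R_{34},R_{41}$, attached to the quadrants. For each of these eight indices $\sigma$ we write $M_\sigma=M\otimes_RR_\sigma$.

Each $R_\sigma$ is flat over $R$, because completions and localizations of noetherian rings are flat. By admissibility, the action of $x^{-1}$ on $Q$ satisfies a monic equation over $S$. So $Q$ is killed by an element of $1+xS[x]$, which is a unit in $R_1$. The other rays are similar, and each quadrant ring contains a ray ring. Thus $Q_\sigma=0$, and the sequences
\begin{equation}\label{eq:acyclic}
0\to L_\sigma\to P_\sigma\xrightarrow{\ \partial\ }(L^*)_\sigma\to0
\end{equation}
are exact. For $\alpha\in L^*$ we can therefore choose $\alpha_i\in P_i$ with $\partial\alpha_i=\alpha$. We call the $\alpha_i$ \textbf{strings} for $\alpha$.

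Suppose that the rays or quadrants $\sigma,\tau$ meet only at the origin. For $r\in R_\sigma$ and $r'\in R_\tau$, every coefficient of $\ol rr'\in\widetilde R$ is then a finite sum. So forms on $P$ extend to pairings $P_\sigma\times P_\tau\to\widetilde R$. On $L_\sigma\times P_\tau$ the pairing $\Omega$ factors through $\partial$, which gives
\begin{equation}\label{eq:eval}
\Omega(\ell,\alpha_i)=\alpha(\ell)\qquad\text{for $\ell\in L_\sigma$, if $\sigma$ meets the ray $i$ only at the origin.}
\end{equation}
For a form $\Delta$ on $P$ and a choice of strings, put
\[
T_\Delta(\alpha_1,\alpha_2,\alpha_3)=\Delta(\alpha_1,\alpha_2)_0+\Delta(\alpha_2,\alpha_3)_0+\Delta(\alpha_3,\alpha_1)_0 .
\]
The \textbf{topological spin} of $\alpha$ is $\theta(\alpha)=T_\Omega(\alpha_1,\alpha_2,\alpha_3)\in k$.

\begin{defn}
A \textbf{quadratic module} is an $R$-module $N$, finitely generated over $S$, with a $\Lambda$-invariant quadratic form $\theta:N\to k$ subject to the following condition. With $b(a,a')=\theta(a+a')-\theta(a)-\theta(a')$, the sum
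\[
B(a,a')=\sum_{n\in\ZZ}b(z^na,a')\,z^n
\]
is finite for all $a,a'$. The module is \textbf{perfect} if $a\mapsto B(\cdot,a)$ is a bijection from $N$ to $N^\vee=\Hom_S(\ol N,S)$.
\end{defn}

The form $B$ is hermitian over $S$. It is \textbf{balanced}: $B(ra,a')=B(a,\ol ra')$ for $r\in R$. We make $N^\vee$ an $R$-module by $(r\phi)(a)=\phi(\ol ra)$. Constant terms identify $N^\vee$ with the $k$-linear functionals that vanish on almost all $z$-translates of each element. Hence duality and perfectness are compatible with coarse-graining.

\begin{prop}
The spin makes $Q$ a quadratic module. Its construction is compatible with isomorphisms of codes, direct sums and coarse-graining.
\end{prop}
\begin{proof}
By \eqref{eq:acyclic}, another choice of $\alpha_1$ differs by some $\ell\in L_1$. This changes $\theta$ by $\omega(\ell,\alpha_2)-\omega(\ell,\alpha_3)$, which is zero by \eqref{eq:eval}. The same holds for $\alpha_2$ and $\alpha_3$. For $u\in P$, the elements $\alpha_i+u$ are strings for $\alpha+\partial u$, and the terms involving $u$ cancel in the cyclic sum. So $\theta$ is a well-defined $\Lambda$-invariant quadratic form on $Q$.

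Its polarization $b(\alpha,\beta)$ is the constant term of
\begin{equation}\label{eq:polar}
\Omega(\alpha_1,\beta_2-\beta_3)+\Omega(\alpha_2,\beta_3-\beta_1)+\Omega(\alpha_3,\beta_1-\beta_2)\in\widetilde R .
\end{equation}
Hence $B(\alpha,\beta)$ is the coefficient of $x^0y^0$ in \eqref{eq:polar}, and it lies in $S$.

Compatibility with isomorphisms and sums is clear. The ring $R_i$ is obtained from the corresponding ring for $k[m\Lambda]$ by extension of scalars. So coarse-graining changes neither the strings nor their pairings under $\omega$.
\end{proof}

\subsection{Nondegeneracy}

\begin{prop}\label{prop:perfect}
The quadratic module of a pure code is perfect.
\end{prop}
\begin{proof}
With indices modulo $4$, consider the complex
\begin{equation}\label{eq:fan}
0\to R\to\bigoplus_iR_i\to\bigoplus_iR_{i,i+1}\to\widetilde R\to0,
\end{equation}
whose maps are the diagonal, $(r_i)\mapsto(r_i-r_{i+1})$, and the sum. We claim that it is exact. It is the union over $c\ge0$ of subcomplexes in which supports are restricted to the square $[-c,c]^2$, to its sums with the four rays, and to its sums with the four quadrants. Each subcomplex is a product over the points of $\ZZ^2$. The factor at a point is one of
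\[
S\to S^4\to S^4\to S,\qquad 0\to S\to S^2\to S,\qquad 0\to0\to S\to S,
\]
according as the point lies in the square, in exactly one half-strip, or in none. All three are exact.

By Lemma~\ref{lem:basic}, $L\to P\to L^*$ is a complex of free modules. Tensor it with \eqref{eq:fan}. The two middle complexes are acyclic by \eqref{eq:acyclic}, so the connecting maps give an isomorphism
\[
D:Q\longrightarrow\ker\big(L\otimes\widetilde R\to P\otimes\widetilde R\big).
\]
Explicitly, $D\beta$ is the sum in $L\otimes\widetilde R$ of the four elements $\ell_{i,i+1}=\beta_i-\beta_{i+1}\in L_{i,i+1}$.

Send $\ell\in L\otimes\widetilde R$ to the functional whose value on $\alpha\in L^*$ is the coefficient of $x^0y^0$ in $\ol{\alpha(\ell)}$. Since $L$ is free, this identifies $L\otimes\widetilde R$ with $\Hom_S(\ol{L^*},S)$. The functional kills $\partial P$ exactly when $\ell$ maps to zero in $P\otimes\widetilde R$. So $D$ is a bijection $Q\to Q^\vee$.

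Finally, by \eqref{eq:eval}, the expression \eqref{eq:polar} equals
\[
\Omega(\alpha_1,\ell_{23})+\Omega(\alpha_2,\ell_{34})+\Omega(\alpha_2,\ell_{41})+\Omega(\alpha_3,\ell_{12})=-\ol{\alpha(D\beta)}.
\]
Thus $B(\cdot,\beta)=-D\beta$.
\end{proof}

\section{Classification}\label{sec:class}

We first show that a pure code is determined by its quadratic module. We then split off the fully mobile charges one at a time. Last, we construct a code from any perfect quadratic module.

\subsection{Pure codes}

\begin{thm}\label{thm:pure}
Pure codes satisfy $\cC\simeq\cC'$ if and only if $(Q,\theta)\cong(Q',\theta')$.
\end{thm}
\begin{proof}
Only sufficiency needs proof. Since $L^*$ and $P$ are free, an isomorphism of quadratic modules lifts to maps $g:L^*\to L'^*$ and $f:P\to P'$ with $\partial'f=g\partial$. Then $f(L)\subset L'$, and $f$ sends strings for $\alpha$ to strings for $g\alpha$. The form $\Delta=\Omega-f^*\Omega'$ therefore satisfies
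\begin{equation}\label{eq:Tzero}
\Delta(L,L)=0,\qquad T_\Delta(\alpha_1,\alpha_2,\alpha_3)=0\quad\text{for all $\alpha$ and all choices of strings.}
\end{equation}
We show that $\Delta$ is negligible.

Define $E:P\to P$ by $\Delta(u,v)=\Omega(u,Ev)$. As both forms are anti-hermitian, also $\Delta(u,v)=\Omega(Eu,v)$. We have $EL\subset L^\perp=L$. Put $E^*\beta=\beta\circ E$ for $\beta\in L^*$. Then $\partial E=E^*\partial$, so the $E\beta_i$ are strings for $E^*\beta$. Polarizing \eqref{eq:Tzero} and comparing with \eqref{eq:polar}, we get $b(\alpha,E^*\beta)=0$ for all $\alpha,\beta$. By Proposition~\ref{prop:perfect}, the image of $E^*$ lies in $\partial P$. Since $L^*$ is free, $E^*=\partial h$ for some $h:L^*\to P$.

Let $\mu(u,v)=\Omega(u,h\partial v)$. Then $\mu(P,L)=0$, and for $\ell\in L$
\[
\mu(\ell,v)=(E^*\partial v)(\ell)=\Delta(\ell,v).
\]
Hence $\Delta-(\mu-\mu^\dagger)$ descends to $P/L\cong\partial P$. By Lemma~\ref{lem:basic}, functionals on $\partial P$ extend uniquely to $L^*$. Applying this in each variable gives an anti-hermitian form $s$ on $L^*$ with
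\[
\Delta(u,v)=\mu(u,v)-\mu^\dagger(u,v)+s(\partial u,\partial v).
\]

Now evaluate $T_\Delta$. The forms $\mu$ and $\mu^\dagger$ both contribute $\sum_i\omega(\alpha_i,h\alpha)$, so they cancel, and \eqref{eq:Tzero} gives $3s(\alpha,\alpha)_0=0$. Anti-hermiticity gives $2s(\alpha,\alpha)_0=0$. Thus $s$ is even, also when $p=2$. Since $L^*$ is free, $s=s'-s'^\dagger$ for some form $s'$, and $\Delta$ is negligible.

Lemma~\ref{lem:split} gives $\cC'\simeq\cC\oplus\cC''$. The modules $Q$ and $Q'\cong Q\oplus Q''$ are free of the same rank over $S$. So $Q''=0$, and $\cC''$ is trivial.
\end{proof}

\subsection{Fully mobile charges}

Write $(x_1,x_2,x_3)=(x,y,z)$ and $t_i=x_i-1$. The $t_i$ form a regular sequence generating $\m$, so
\begin{equation}\label{eq:m}
\Hom_R(\m,R)=R,\qquad\Ext^1_R(\m,R)=0.
\end{equation}
Let $W$ and $V$ be free with bases $e_1,e_2,e_3$ and $v_1,v_2,v_3$. Define $\pi:W\to R$ by $\pi e_i=\ol{t_i}$, and put $g=\sum_it_iv_i$. For $\epsilon\in k$ with $2\epsilon=0$, give $P_\epsilon=W\oplus V$ the anti-hermitian form
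\[
\Omega_\epsilon(v_i,e_j)=\delta_{ij},\qquad\Omega_\epsilon(V,V)=0,\qquad\Omega_\epsilon(w,w')=\epsilon\,\ol{\pi w}\,\pi w'.
\]
This form is even and has the Lagrangian summand $V$, so $P_\epsilon$ is standard. We have $\Omega_\epsilon(g,w)=\pi w$. By \eqref{eq:m}, an element $w+v$ is orthogonal to $\ker\pi$ exactly when $v\in Rg$. Hence $L_\epsilon=\ker\pi\oplus Rg$ is Lagrangian.

We put $\cT_\epsilon=(P_\epsilon,L_\epsilon)$. The code $\cT_0$ is the three-dimensional toric code, with plaquette operators generating $\ker\pi$ and star operator $g$. For $p=2$, $\cT_1$ is the fermionic toric code. Since $P_\epsilon/L_\epsilon\cong\m\oplus V/Rg$, the charge module is $k$, through $\alpha\mapsto\alpha(g)\bmod\m$. Any $w_i\in W\otimes R_i$ with $\pi w_i=1$ are strings for its generator, whose spin is therefore $3\epsilon=\epsilon$.

\begin{prop}\label{prop:mobile}
Let $a\in Q$ satisfy $\m a=0$, and let $\chi:Q\to R/\m=k$ be an $R$-linear map with $\chi(a)=1$. Then $2\theta(a)=0$. For every sufficiently large power $q$ of $p$,
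\[
\cC^{(q)}\simeq\cT_{\theta(a)}\oplus\cC'',
\]
where $\cC''$ has quadratic module $(\ker\chi,\theta)^{(q)}$.
\end{prop}
\begin{proof}
The hypotheses survive coarse-graining. We construct a map $P_\epsilon\to P$ to which Lemma~\ref{lem:split} applies. Let $\alpha\in L^*$ represent $a$.

\emph{Step 1: the star operator.} We arrange that some $\ell\in L\cap\m P$ satisfies
\begin{equation}\label{eq:star}
\alpha(\ell)=1,\qquad\chi(\beta)=\beta(\ell)\bmod\m\quad\text{for all }\beta\in L^*.
\end{equation}
For a power $q$ of $p$, let $\rho_q=\sum_{\lambda\in q\Lambda}x^\lambda$. The increasing union $I=\bigcup_qR\rho_q$ is the $\m$-power torsion submodule of the injective module $\Hom_k(R,k)$ of all formal series. So $I$ is injective, and evaluation gives $\ol L\otimes_RI\cong\Hom_R(L^*,I)$ \cite[VI.5.3]{CE}. Apply this to the map $\beta\mapsto\chi(\beta)\rho_1$. For every large $q$ we obtain $\ell\in L$ with $\chi(\beta)\rho_1=\beta(\ell)\rho_q$ for all $\beta$. Taking constant terms and coarse-graining by $q$ gives the second identity in \eqref{eq:star}.

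As $\chi$ kills $\partial P$, we have $\Omega(\ell,P)\subset\m$, so $\ell\in\m P$. Also $\alpha(\ell)=1-r$ with $r\in\m$. Add one ancilla per site, with stabilizer $Z$. Extend $\alpha$ by $\alpha(Z)=1$, and replace $\ell$ by $\ell+\ol rZ$. Now \eqref{eq:star} holds.

\emph{Step 2: membranes.} Since $\ell\in\m P$, there is a map $j:V\to P$ with $jg=\ell$. Write $j^*\Omega=\Psi-\Psi^\dagger$. The element $\Psi(g,g)$ lies in $\m$, and it is self-conjugate because $\Omega(\ell,\ell)=0$. It is therefore a $k$-linear combination of the elements $\ol{(1-x^\lambda)}(1-x^\lambda)$. Every element of $\m$ is $\gamma(g)$ for some linear $\gamma:V\to R$. After subtracting from $\Psi$ a combination of the hermitian forms $\ol{\gamma(v)}\gamma(v')$, we may assume that $\Psi(g,g)=0$.

Next we coarse-grain by $p$, to make all values of $\Psi$ lie in $\m$. Put $\nu_i=1+x_i+\dots+x_i^{p-1}=t_i^{p-1}$ and $\nu=\nu_1\nu_2\nu_3$. Replace $V$ by the $k[p\Lambda]$-span of the elements $v_i'=(\nu/\nu_i)v_i$, and replace $j,\Psi$ by the restrictions of $j,\pr\circ\Psi$. The new $g$ is $\sum_i(x_i^p-1)v_i'=\nu g$, and the new $\ell$ is $\nu\ell$. The identity $\Psi(g,g)=0$ persists. So does \eqref{eq:star}, because the exponents of $\nu$ represent each class of $\Lambda/p\Lambda$ once and include $0$. For $l\notin\{i,i'\}$, the value $\Psi(v_i',v_{i'}')$ is divisible by $\ol{\nu_l}\nu_l$, hence by $t_l^p=x_l^p-1$. So the new $\Psi$ takes values in the augmentation ideal. We return to the notation $R,V,g$.

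The linear functional $\Psi(g,\cdot)$ kills $g$. It is thus a combination $\sum_{i<l}c_{il}\kappa_{il}$ of the Koszul relations, where $\kappa_{il}$ sends $v_i$ to $t_l$, $v_l$ to $-t_i$, and the third basis vector to $0$. Its values lie in $\m^2$, and the $t_i$ are independent in $\m/\m^2$. So all $c_{il}$ lie in $\m$. Write $c_{il}=\ol{\gamma_{il}(g)}$ and put
\[
\Psi_1(v,v')=\sum_{i<l}\ol{\gamma_{il}(v)}\,\kappa_{il}(v'),\qquad\Psi_2=\Psi-\Psi_1.
\]
Then $\Psi_1(V,g)=0$ and $\Psi_2(g,V)=0$. With $\mu_V=\Psi_1-\Psi_2^\dagger$, we get
\begin{equation}\label{eq:VV}
j^*\Omega=\mu_V-\mu_V^\dagger,\qquad\mu_V(V,g)=0.
\end{equation}

\emph{Step 3: strings.} Since $\m a=0$, there is a map $f:W\to P$ with $\partial fw=(\pi w)\alpha$. It sends $\ker\pi$ into $L$. By \eqref{eq:m}, the functional $\alpha\circ f$ on $\ker\pi$ extends to some $\tau\in W^*$. The form $\mu_W(w,w')=\tau(w)\pi w'$ vanishes on $W\times\ker\pi$ and agrees with $f^*\Omega$ on $\ker\pi\times W$. Hence $f^*\Omega-(\mu_W-\mu_W^\dagger)$ descends to $\m$. By \eqref{eq:m},
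\begin{equation}\label{eq:WW}
\Omega(fw,fw')=(\mu_W-\mu_W^\dagger)(w,w')+s\,\ol{\pi w}\,\pi w'
\end{equation}
for some $s\in R$ with $\ol s=-s$. Write $s=\epsilon+s'-\ol{s'}$ with $\epsilon=s_0$, so that $2\epsilon=0$. If $w_i\in W\otimes R_i$ and $\pi w_i=1$, then the $fw_i$ are strings for $\alpha$. In $T_\Omega$ the contributions of $\mu_W$ and $\mu_W^\dagger$ cancel, so $\theta(a)=3\epsilon=\epsilon$.

\emph{Step 4: splitting.} The map $(f,j):P_\epsilon\to P$ sends $L_\epsilon$ into $L$. Let $\Delta=\Omega_\epsilon-(f,j)^*\Omega$. Its blocks on $V\times V$ and $W\times W$ are negligible by \eqref{eq:VV} and \eqref{eq:WW}. Moreover,
\[
\Delta(g,w)=\pi w-\alpha(\ell)\,\pi w=0.
\]
The mixed blocks equal $\mu-\mu^\dagger$ for $\mu(w+v,w'+v')=\Delta(w,v')$, so they are negligible too. Lemma~\ref{lem:split} splits off $\cT_\epsilon$. The projection onto its charge module is $\beta\mapsto\beta(\ell)\bmod\m$, which is $\chi$. The other summand therefore has charge module $\ker\chi$, with the restriction of $\theta$ as its spin.
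\end{proof}

\begin{thm}\label{thm:main}
Let $\cC,\cC'$ be codes, and fix any frame admissible for both. Then $\cC\sim\cC'$ if and only if there is a $k$-linear bijection $\phi:Q\to Q'$ that satisfies $\theta'\circ\phi=\theta$ and commutes with a subgroup of finite index in $\Lambda$.
\end{thm}
\begin{proof}
An equivalence induces such a bijection. For the converse, we coarse-grain so that $\phi$ is $R$-linear and $\m A=0$, and use induction on $\dim_kA$. The case $A=0$ is Theorem~\ref{thm:pure}.

Let $0\neq a\in A$. No element of $1+\m$ kills $a$, so by Krull's intersection theorem $a\notin\m^nQ$ for some $n$. If $q\ge n$ is a power of $p$, then $x_i^q-1\in\m^n$. After coarse-graining by $q$ we thus have $a\notin\m Q$, and there is an $R$-linear map $\chi:Q\to k$ with $\chi(a)=1$.

Apply Proposition~\ref{prop:mobile} to $(a,\chi)$ and to $(\phi a,\chi\phi^{-1})$, with the same coarse-graining. It splits the same code $\cT_{\theta(a)}$ off both sides. The remaining summands have isomorphic quadratic modules and fewer fully mobile charges. They are equivalent by induction.
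\end{proof}

\subsection{Normal forms}

Let $U$ be an $R$-module that is free of finite rank over $S$, and let $X,Y$ denote the actions of $x,y$ on $U$. On the free module $F=U\otimes_SR$, put $\xi=X^{-1}\otimes x$ and $\eta=Y^{-1}\otimes y$. Then $F=\bigoplus_{m,n}\xi^m\eta^nU$, so we have the Koszul resolution
\begin{equation}\label{eq:koszul}
0\to F\xrightarrow{\ d'\ }F^2\xrightarrow{\ d\ }F\to U\to0,\qquad d'=\begin{pmatrix}\eta-1\\1-\xi\end{pmatrix},\quad d=\begin{pmatrix}\xi-1&\eta-1\end{pmatrix}.
\end{equation}

Now let $U=N$ be a perfect quadratic module. This is the same as a free $S$-module with a unimodular quadratic form and two commuting isometries $X,Y$. There is an $S$-valued form $\psi$ with $\psi+\psi^\dagger=B$ and $\psi(a,a)_0=\theta(a)$. Indeed, in an $S$-basis $(a_i)$, keep the entries of $B$ above the diagonal, and let $\psi(a_i,a_i)$ be $\theta(a_i)$ plus the terms of positive degree in $B(a_i,a_i)$. The form $\psi$ need not be invariant under $X$ and $Y$.

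Extend $B$ and $\psi$ to $R$-valued forms on $F$, and extend $B$ diagonally to $F^2$. The operators $\xi,\eta$ are unitary for $B$. Define a form on $F^2$ by
\begin{equation}\label{eq:model}
\Omega(u,v)=B(u,Jv)-\psi(du,dv),\qquad J=\begin{pmatrix}1-\xi&1\\\xi\eta^{-1}-\xi-\eta^{-1}&1-\eta^{-1}\end{pmatrix}.
\end{equation}
This construction is related to the matrices of \cite{Haah3D} and to the fractal spin liquids of \cite{Yoshida}.

\begin{prop}\label{prop:model}
The form \eqref{eq:model} is symplectic, $d'F$ is Lagrangian, and the associated quadratic module is $N$. The coarse-graining $\mathcal K(N)=(F^2,d'F)^{(4)}$ is a pure code, with quadratic module $N^{(4)}$.
\end{prop}
\begin{proof}
Taking adjoints with respect to $B$, direct multiplication gives
\[
J+J^\dagger=d^\dagger d,\qquad\det J=1,\qquad Jd'=\xi\eta\,d^\dagger.
\]
The first identity shows that $\Omega$ is anti-hermitian. The function $\Omega(u,u)_0$ is then additive and translation-invariant. For $u=(a,0)$ with $a\in N$, it equals $2\theta(a)-\theta(X^{-1}a)-\theta(a)=0$, and similarly for $u=(0,a)$. So $\Omega$ is even.

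Write $\psi(w,w')=B(w,Gw')$. Then $\Omega(u,v)=B(u,J(1-n)v)$ with $n=d'(\xi\eta)^{-1}Gd$. Since $n^2=0$, the form is symplectic. Also $\Omega(u,d'w)=B(du,\xi\eta w)$. Hence $(d'F)^\perp=\ker d=d'F$, the syndrome map is identified with $d$, and the charge module is $N$.

Strings for $a\in N\subset F$ are
\[
\alpha_1=\Big(-\sum_{n\ge0}\xi^na,\ 0\Big),\qquad\alpha_2=\Big(0,\ -\sum_{n\ge0}\eta^na\Big),\qquad\alpha_3=\Big(\sum_{n<0}\xi^na,\ 0\Big).
\]
The constant terms of $B(\alpha_1,J\alpha_2)$, $B(\alpha_2,J\alpha_3)$ and $B(\alpha_3,J\alpha_1)$ are $2\theta(a)$, $2\theta(a)$ and $0$. The terms with $\psi$ contribute $-3\theta(a)$. So the spin of $a$ is $\theta(a)$.

It remains to show that $P^{(4)}$ is stably standard for every symplectic module $P$. The argument is that of \cite{HaahQCA}. Writing $\Omega=\mu-\mu^\dagger$ gives a class in the quadratic $L$-group $L_2(R)$, and forms of class zero are stably standard. For a Laurent polynomial ring $R'$ over $k$, the Laurent extension theorem \cite{Ranicki} gives a natural splitting $L_n(R'[t^{\pm1}])\cong L_n(R')\oplus L_{n-1}(R')$. Thus $L_2(R)$ is the sum of the groups $L_{2-|\Sigma|}(k)$ over subsets $\Sigma\subset\{x,y,z\}$, and the summand for $\Sigma$ is induced from the subring in the variables $\Sigma$. These groups are killed by $4$, and $L_{-1}(k)=0$. Each nonzero summand therefore omits a variable. Coarse-graining by $4$ in that variable turns an induced form into four copies of a form, so its class becomes zero.
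\end{proof}

\begin{thm}\label{thm:structure}
For every code $\cC$ there is an $m$ such that $(Q,\theta)^{(m)}$ is an orthogonal sum $A\oplus N$, where $\Lambda$ acts trivially on $A$ and $N$ is perfect. Moreover,
\[
\cC^{(4m)}\sim\cT_0^{\oplus r}\oplus\cT_1^{\oplus s}\oplus\mathcal K(N),
\]
where $r+s=\dim_kA$, and $s$ is $0$ if $\theta|_A=0$ and $1$ otherwise. For odd $p$ we have $s=0$. Conversely, the right side is a code for all such $r,s$ and every perfect $N$.
\end{thm}
\begin{proof}
Split off toric codes as in the proof of Theorem~\ref{thm:main}, until a pure code remains. Its quadratic module $N$ is perfect by Proposition~\ref{prop:perfect}. The form $b$ vanishes on $A$, since $B$ takes values in $S$ and $A$ is torsion. So $\theta|_A$ is zero for odd $p$ and linear for $p=2$. Choose a basis of $A$ with at most one vector of nonzero spin, and apply Theorem~\ref{thm:main} and Proposition~\ref{prop:model}.
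\end{proof}

\section{Entanglement renormalization}\label{sec:RG}

Renormalization compares a code $\cC$ with $\cC^{(q)}$, regarded as codes on the same lattice. By Theorem~\ref{thm:main}, this is a question about quadratic modules. When $q$ is a power of $p$, coarse-graining is restriction of scalars along the Frobenius map $r\mapsto r^q$. It multiplies the rank of $Q$ over $S$ by $q$. We show that all but a bounded part of the result is hyperbolic, and that there are only finitely many possibilities for the bounded part.

\subsection{Hyperbolic modules and CSS codes}

Let $U$ be an $R$-module that is free of finite rank over $S$. The \textbf{hyperbolic} module $H(U)$ is $U\oplus U^\vee$ with $\theta(u,\phi)=\phi(u)_0$. It is perfect.

Take a resolution $0\to F_2\xrightarrow{d_2}F_1\xrightarrow{d_1}F_0\to U\to0$ by finitely generated free modules, for example \eqref{eq:koszul}. The complex $0\to F_0^*\to F_1^*\to F_2^*$ is exact, because $U$ has codimension two. So we obtain a CSS code
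\[
\cB(U)=\big(F_1\oplus F_1^*,\ d_2F_2\oplus d_1^*F_0^*\big).
\]
Part 1 of the next lemma is a case of the rigidity theorem of \cite{Song}.

\begin{lem}\label{lem:css}
\begin{enumerate}
\item Up to $\approx$, the code $\cB(U)$ depends only on the module $U$. Moreover, $\cB(U\oplus U')\approx\cB(U)\oplus\cB(U')$ and $\cB(U)^{(m)}\approx\cB(U^{(m)})$.
\item The quadratic module of $\cB(U)$ is $H(U)$.
\end{enumerate}
\end{lem}
\begin{proof}
1. By Schanuel's lemma, two such resolutions become isomorphic after adding complexes $R\xrightarrow{1}R$. These additions contribute ancillas in eigenstates of $X$ or of $Z$. An isomorphism $g$ of the middle terms gives the QCA $g\oplus(g^*)^{-1}$. It preserves the trivial code, so \eqref{eq:circuit} applies. Sums and coarse-grainings of resolutions are again resolutions.

2. The dual of \eqref{eq:koszul} is a Koszul resolution of $U^\vee$, so the charge module is $U\oplus U^\vee$. Each summand has strings made of only one type of Pauli operator, so $\theta$ vanishes on it. By Proposition~\ref{prop:perfect}, $B$ identifies the second summand with the dual of the first.
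\end{proof}

\subsection{Quadratic modules under Frobenius}

\begin{prop}\label{prop:frobenius}
Let $N$ be a perfect quadratic module. Let $\cO_1,\dots,\cO_t$ be the coordinate rings of the normalizations of the irreducible components of its support. There are integers $e<e'$ and a module $U=\bigoplus_i\cO_i^{n_i}$ such that
\[
N^{(p^{e'})}\cong N^{(p^e)}\oplus H(U),\qquad U^{(p)}\cong U^{\oplus p}.
\]
\end{prop}

We may assume that $N\ne0$. Let $\mathfrak r$ be the radical of the annihilator of $N$. It is stable under the involution because $N\cong N^\vee$. Replacing $N$ by $N^{(q)}$ for a large power $q$ of $p$ leaves the support unchanged and makes the annihilator equal to $\mathfrak r$. The reduced ring $R/\mathfrak r$ then embeds in the $S$-linear endomorphisms of $N$, so it is finite and torsion-free over $S$.

Its normalization $\cO=\prod_i\cO_i$ is finite over $S$ and inherits the involution. Each $\cO_i$ is the coordinate ring of a smooth affine curve over a finite field. It is therefore a Dedekind domain with finite class group. We write $K_i$ for its fraction field, so that $\cO\otimes_Sk(z)=\prod_iK_i$.

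Let $\mathcal F_c$ be the class of perfect quadratic modules $N'$, killed by $\mathfrak r$, for which there exist
\begin{itemize}
\item an $\cO$-submodule $M$ of $N'\otimes_Sk(z)$, with $M\subset N'$ and $\dim_kN'/M\le c$;
\item an $S$-valued form $\psi$ on $M$, balanced over $\cO$, with $\theta(v)=\psi(v,v)_0$ for $v\in M$.
\end{itemize}
In this situation $B=\psi+\psi^\dagger$ on $M$, and $M\subset N'\subset M^\vee$ with $\dim_kM^\vee/M\le2c$.

\begin{lem}\label{lem:F}
\begin{enumerate}
\item There is a $c$ such that $N^{(q)}\in\mathcal F_c$ for every power $q$ of $p$.
\item For fixed $c$, every member of $\mathcal F_c$ of sufficiently large rank over $S$ is an orthogonal sum of some $H(\cO_i)$ and another member of $\mathcal F_c$.
\item $\mathcal F_c$ has finitely many isomorphism classes of each rank.
\end{enumerate}
\end{lem}
\begin{proof}
1. Choose $0\neq\delta\in S$ with $\delta\cO\subset R/\mathfrak r$. Put $M=(1-z)\delta\,\cO N\subset(1-z)N$ and $\psi=B/(1-z)$. This form is balanced, and it is $S$-valued on $M$. For $v=(1-z)a$ we have
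\[
\psi(v,v)_0=\big((1-z^{-1})B(a,a)\big)_0=b(a,a)-b(za,a)=\theta(v).
\]
Let $c=\dim_kN/M$, which is finite. Frobenius extends to $\cO$ and commutes with the involution. So $M^{(q)}$ is an $\cO$-module, and the coarse-grained $\psi$ is balanced. The codimension of $M^{(q)}$ in $N^{(q)}$ is still $c$.

2. Let $N'\in\mathcal F_c$ have large rank. Then for some $i$ the $K_i$-component $V$ of $N'\otimes_Sk(z)$ has large dimension. We first construct a $K_i$-subspace $W\subset V$ of dimension $2c+2$ with $\psi(W,W)=0$.

Suppose that a smaller such $W$ has been found. The conditions $\psi(v,W)=\psi(W,v)=0$ define a subspace of bounded codimension in $V$. Choose a complement of $W$ in it. On this complement, consider the equations $\psi(v,rv)=0$, with $r$ running through a basis of $K_i$ over $k(z)$. They amount to $n=2[K_i:k(z)]$ quadratic forms over the field $k(z+z^{-1})$. Over this field, $n$ quadratic forms in more than $4n$ variables have a common nonzero zero, by the Tsen--Lang theorem \cite[Chapter 5]{Pfister}. For such a zero $v$, the balanced form $\psi$ vanishes on $W+K_iv$. This completes the construction of $W$.

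The module $U_1=W\cap M$ is a direct summand of $M$, so $M^\vee\to U_1^\vee$ is surjective. The image of $M$ in $U_1^\vee$ thus has codimension at most $2c$. By the invariant factor theorem over Dedekind domains, this image contains a direct summand of $U_1^\vee$ of rank two. By Steinitz's theorem, that summand has a summand isomorphic to $\cO_i^\vee$. Dualizing, we find a summand $U_0\cong\cO_i$ of $U_1$ for which $M\to U_0^\vee$ is surjective.

Let $\sigma:U_0^\vee\to M$ be an $\cO$-linear section, so that $B(u,\sigma\phi)=\phi(u)$ for $u\in U_0$. Define $\rho:U_0^\vee\to U_0$ by
\[
\phi'(\rho\phi)=\psi(\sigma\phi,\sigma\phi')\qquad\text{for all }\phi'\in U_0^\vee.
\]
It is $\cO$-linear because $\psi$ is balanced. Since $\theta$ vanishes on $U_0$,
\[
\theta(u+\sigma\phi-\rho\phi)=\psi(\sigma\phi,\sigma\phi)_0+\phi(u-\rho\phi)_0=\phi(u)_0.
\]
We have obtained an isometric $\cO$-linear map $H(U_0)\to M$. As $H(U_0)$ is perfect, the map is injective and its image splits off orthogonally from both $M$ and $N'$. The two complements, with the restriction of $\psi$, show that the remaining summand lies in $\mathcal F_c$.

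3. By Proposition~\ref{prop:finite}, there are finitely many possibilities for $(M,B)$. For each of them, there are finitely many modules $N'$ between $M$ and $M^\vee$. Finally, $\theta$ is determined by $B$ and by its values on an $S$-basis of $N'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:frobenius}]
By Lemma~\ref{lem:F}, for every $e$ we have
\[
N^{(p^e)}\cong N_e\oplus\bigoplus_iH(\cO_i)^{n_i(e)},
\]
with $N_e$ taken from a finite list. Let $h$ be a common multiple of the class numbers of the $\cO_i$. Along an infinite subsequence, $N_e$ and the residues $n_i(e)\bmod h$ are constant, and each $n_i(e)$ is nondecreasing. Take $e<e'$ in this subsequence and put $n_i=n_i(e')-n_i(e)$. This gives the first isomorphism.

The $\cO_i$-module $\cO_i^{(p)}$ is projective of rank $[K_i:K_i^p]=p$. By Steinitz's theorem, the sum of $h$ copies of it is free. Since $h$ divides each $n_i$, the second isomorphism follows.
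\end{proof}

\subsection{Bifurcation and foliation}

In this subsection $\cC$ is a code in a standard module, so that circuits can act on it.

\begin{thm}\label{thm:RG}
For every code $\cC$ there are an integer $m$, a power $q>1$ of $p$, and a CSS code $\cB$ such that
\[
\cC^{(mq)}\approx\cC^{(m)}\oplus\cB,\qquad\cB^{(p)}\approx\cB^{\oplus p}.
\]
One can take $\cB=\bigoplus_i\cB(\cO_i)^{\oplus n_i}$, where the $\cO_i$ are the coordinate rings of the normalizations of the curves in the support of $Q^{(m)}$.
\end{thm}
\begin{proof}
Apply Theorem~\ref{thm:structure}, and then Proposition~\ref{prop:frobenius} to the perfect summand. The summand $A$ has trivial action, so further coarse-graining does not change it. We obtain $m$, $q$ and $U$ with $Q^{(mq)}\cong Q^{(m)}\oplus H(U)$ as quadratic modules, and $U^{(p)}\cong U^{\oplus p}$. Put $\mathcal D=\cC^{(m)}$ and $\cB=\cB(U)$. By Lemma~\ref{lem:css} and Theorem~\ref{thm:main},
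\[
\mathcal D^{(q)}\sim\mathcal D\oplus\cB,\qquad\cB^{(p)}\approx\cB^{\oplus p}.
\]

It remains to replace the first equivalence by a circuit. Let $\gamma\in\mathfrak C$ be the class of a QCA that implements it. Coarse-graining by $q$ induces an injective endomorphism $\varphi$ of the finite group $\mathfrak C$, hence an automorphism. The equivalence $\mathcal D^{(q^{j+1})}\sim\mathcal D^{(q^j)}\oplus\cB^{(q^j)}$ is implemented by a QCA of class $\varphi^j\gamma$. Composing these for $0\le j<n$ gives
\[
\mathcal D^{(q^n)}\sim\mathcal D\oplus\bigoplus_{j<n}\cB^{(q^j)},
\]
with class $\sum_{j<n}\varphi^j\gamma$. This class is zero when $n$ is $|\mathfrak C|$ times the order of $\varphi$. Then \eqref{eq:circuit} applies. Replace $q$ by $q^n$, and $\cB$ by the sum of $1+q+\dots+q^{n-1}$ copies of it.
\end{proof}

\begin{exmp}
For $p=2$, the cubic code is $\cB(U)$ with $U=R/(1+x+y+z,\,1+xy+yz+zx)$. Put $s=1+x$ and $t=1+y$. Eliminating $z$ leaves the equation $s^2+st+t^2=0$. The normalization is $\cO=\mathbb F_4[s,(1+s^3)^{-1}]$, and $U$ consists of the $f\in\cO$ with $f(0)\in\mathbb F_2$. Every $f\in\cO$ is uniquely $f_1^2+sf_2^2$ with $f_1,f_2\in\cO$, and $f\in U$ exactly when $f_1\in U$. So $U^{(2)}\cong U\oplus\cO$ and $\cO^{(2)}\cong\cO\oplus\cO$. This recovers the bifurcation found in \cite{HaahBif}.
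\end{exmp}

Let $\Pi\subset\Lambda$ be a direct summand of rank two. With the Koszul resolution for a basis of $\Pi$, the code $\cB(k[\Lambda/\Pi])$ consists of a two-dimensional toric code on each coset of $\Pi$. We call it a \textbf{stack}. We say that $\cC$ is \textbf{foliated} if, for some $m\ge1$ and $q\ge2$, we have $\cC^{(mq)}\approx\cC^{(m)}\oplus\cB$ with $\cB$ a finite sum of stacks.

Let $Q^{\mathrm{pl}}$ be the span of the charges that are fixed by a subgroup of $\Lambda$ of rank at least two. It is a submodule, and its formation commutes with sums and coarse-graining.

\begin{cor}\label{cor:foliated}
A code is foliated if and only if $Q/Q^{\mathrm{pl}}$ is finite.
\end{cor}
\begin{proof}
Suppose that the code is foliated, and choose a frame that is admissible for it and for the stacks involved. The rank of $Q/Q^{\mathrm{pl}}$ over $S$ is additive, is invariant under equivalence, and vanishes for stacks. Coarse-graining by $q$ multiplies it by $q$. So this rank is zero, and $Q/Q^{\mathrm{pl}}$ is finite.

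Conversely, $Q^{\mathrm{pl}}$ is generated by finitely many charges, each fixed by $m_0\Pi_j$ for some integer $m_0$ and some direct summand $\Pi_j$ of rank two. If $Q/Q^{\mathrm{pl}}$ is finite and $m_0$ divides $m$, then every curve in the support of $Q^{(m)}$ has one of the rings $k[\Lambda/\Pi_j]$ as its coordinate ring. These rings are normal. Apply Theorem~\ref{thm:RG} to $\cC^{(m_0)}$.
\end{proof}

\appendix

\section{Hermitian lattices}\label{app}

The result below is a function field version of Hermite's finiteness theorem. We include a proof to cover characteristic two and inseparable extensions of $k(z)$.

Let $\cO$ be a finite product of Dedekind domains, finite and torsion-free over $S$, with an involution extending that of $S$. A \textbf{hermitian lattice} is a finitely generated $\cO$-module $M$, torsion-free over $S$, with a nondegenerate balanced hermitian form $B:M\times M\to S$. We regard $M\subset M^\vee$ as submodules of $M\otimes_Sk(z)$. The \textbf{defect} of $M$ is $\dim_kM^\vee/M$.

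\begin{prop}\label{prop:finite}
There are finitely many isomorphism classes of hermitian lattices with a given rank over $S$ and defect at most $c$.
\end{prop}
\begin{proof}
Idempotents fixed by the involution split $M$ orthogonally. So we may assume that $\cO$ is a domain, or a product of two domains exchanged by the involution. In the second case $M=U\oplus U'$, where both summands are isotropic and $U'$ has codimension at most $c$ in $U^\vee$. There are finitely many $U$, by Steinitz's theorem and the finiteness of the class group. For each $U$ there are finitely many $U'$.

Let $\cO$ be a domain, and use induction on the rank. It suffices to find in $M\neq0$ a nonzero nondegenerate sublattice $D$ that belongs to a finite list depending only on $\cO$ and $c$. Indeed, $M/(D\oplus D^\perp)$ embeds in $D^\vee/D$. So $D^\perp$ has bounded defect and smaller rank, and $M$ lies between $D\oplus D^\perp$ and its dual.

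We first find a short vector. Choose an $S$-basis $(r_j)$ of $\cO$ whose members are integral over $k[z]$; this can be arranged by multiplying them by powers of $z$. Let $S_0=k[z]_{(z)}$. Choose an $S_0$-lattice $E_0$ of full rank in $M\otimes_Sk(z)$ that is stable under all $r_j$. Put
\[
E_\infty=\{v:B(v,E_0)\subset S_0\},
\]
which is a lattice over the local ring $\ol{S_0}$ at infinity. The triples $(M,E_0,E_\infty)$ and $(M^\vee,E_0,E_\infty)$ define vector bundles on $\mathbb P^1_k$. The form $B$ makes them dual up to the map $z\mapsto z^{-1}$, so their degrees are opposite. The degrees differ by the defect, so the first bundle has degree at least $-c/2$. By the Riemann--Roch theorem there is a nonzero
\[
v\in M\cap z^{-c}E_0\cap E_\infty.
\]
The Laurent polynomials $B(v,r_jv)$ lie in $z^{-c}S_0$, so their exponents are bounded below. Their conjugates $B(v,\ol{r_j}v)$ are fixed $S$-linear combinations of them, so their exponents are bounded above too. Thus the form on $\cO v$ belongs to a finite list. If it is nonzero, it is nondegenerate, and we take $D=\cO v$.

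Otherwise, let $U$ be the saturation of $\cO v$ in $M$. It is an isotropic direct summand of rank one over $\cO$. The image $U'$ of $M\to U^\vee$ has codimension at most $c$, so the pair $(U,U')$ belongs to a finite list. Choose a section $\sigma:U'\to M$. The lattice $D=U\oplus\sigma U'$ is nondegenerate, and it is determined by $(U,U')$ and the hermitian form $\sigma^*B$ on $U'$.

Adding $\rho\in\Hom_\cO(U',U)$ to $\sigma$ changes this form by $\mu+\mu^\dagger$, where $\mu(\phi,\phi')=\phi'(\rho\phi)$. These forms $\mu$ have finite index among all balanced forms on $U'$. The balanced hermitian forms on $U'$ make up a finitely generated $k[z+z^{-1}]$-module, and each of them satisfies
\[
(2-z-z^{-1})\beta=(1-z)\beta+\big((1-z)\beta\big)^\dagger.
\]
So they fall into finitely many classes modulo the allowed changes. Hence $D$ belongs to a finite list.
\end{proof}

\end{document}
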